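\documentclass[reqno,centertags,12pt]{amsart}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\bb}{\mathbb}
\newcommand{\cc}{\mathcal}
\newcommand{\f}{\frac}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\nn}{\mathsf{n}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A Birman--Schwinger Principle for Complex Potentials]{A Birman--Schwinger Principle for Complex Perturbations of Jacobi and Schr\"odinger Operators}
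\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give two-sided bounds, matching up to logarithms, for the eigenvalues that a complex potential with $|V|\le W$ can create when added to a real Jacobi or Schr\"odinger operator $H$ with arbitrary bounded coefficients, in any dimension. The bounds count negative eigenvalues of the selfadjoint operators $|H-z|-W$. For every discrete $H$ we deduce the optimal Lieb--Thirring exponent above one, and we show that quantum transport decides whether Kato's exponent can be improved.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the discrete spectrum of $H+V$, where $V$ is a complex potential and $H$ is a selfadjoint operator of one of two kinds:
\begin{enumerate}
\item[(J)] $H$ is a bounded real symmetric matrix on $\ell^2(X)$, with $X$ countable. The main examples are Jacobi matrices and their analogs on $\bb Z^d$.
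\item[(S)] $H=-\Delta+V_0$ on $L^2(X)$, with $X=\bb R^d$ and $V_0$ real and bounded.
\end{enumerate}
Nothing is assumed about the spectrum of $H$. We ask how many eigenvalues $V$ can create, and how far from the real axis, if all that is known is a bound $|V|\le W$. Sums over $\la$ will run over the eigenvalues of $H+V$ outside $\si(H)$, counted with algebraic multiplicity.

For real $V$ and energies $x<\inf\si(H)$, the Birman--Schwinger principle gives a complete answer. The largest possible number of eigenvalues below $x$ is $n_W(x)$, where we define, for all $z\notin\si(H)$,
\begin{equation}\label{nW}
n_W(z)=\#\bigl\{\text{eigenvalues of }W^{1/2}|H-z|^{-1}W^{1/2}\text{ exceeding }1\bigr\}.
\end{equation}
Equivalently, $n_W(z)$ is the number of negative eigenvalues of $|H-z|-W$.

For complex $V$ there is no variational principle, and the general results go in one direction only. In case (J), Hansmann's extension \cite{Ha13} of Kato's inequality \cite{Ka87} gives
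\begin{equation}\label{Kato}
\sum_\la\dist(\la,\si(H))^p\le K_p\|V\|_p^p,\qquad p>1.
\end{equation}
Finer bounds are known for special $H$. For reflectionless Jacobi matrices with finite gap spectrum $\E$, Christiansen and Zinchenko \cite{CZ17}, extending \cite{HK11}, proved that
\begin{equation}\label{CZ}
\sum_\la\f{\dist(\la,\E)^{p+\eps}(1+|\la|)^{\f{1-3\eps}2}}{\dist(\la,\partial\E)^{\f12}}\le L_{\eps,p,\E}\|V\|_p^p,\qquad p\ge1,\ \eps>0,
\end{equation}
also for tridiagonal perturbations. For $H=-\Delta$, Frank and Sabin \cite{FS17} and Frank \cite{Fr18} obtained bounds in which the exponent on the left is smaller than $p$ when $1<p<d$. These finer bounds share one method, developed in \cite{BGK09,DHK09}. A Schatten norm of the Birman--Schwinger operator controls a perturbation determinant, and the growth of the determinant controls its zeros.

The method does not tell us whether the eigenvalues it permits really occur. This has been tested on explicit examples over the free background \cite{Bo17,BS21,BP25}. In particular, B\"ogli and \v Stampach \cite{BS21} showed that \eqref{CZ} fails for $\eps=0$ and $\E=[-2,2]$, which answered the question left open in \cite{HK11,CZ17}. The closest general result is due to B\"ogli and Cuenin \cite{BC23}, who turn a large norm of $W^{1/2}\Im(H-z)^{-1}W^{1/2}$ into \emph{one} eigenvalue at $z$. Cuenin and Frank \cite{CF24} ask whether the bounds on eigenvalue sums are sharp, and for a conceptual explanation of their unusual form.

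We show that the function \eqref{nW} governs the whole complex spectrum. Call $W$ an \emph{envelope of size $N$}, where $N\ge2$ is an integer, if $0\le W\le N$ and
\begin{itemize}
\item in case (J), $\|H\|\le N$ and $W$ is supported on at most $N$ points;
\item in case (S), $\|V_0\|_\infty\le N$ and $W$ is supported in $[-N,N]^d$.
\end{itemize}
Our main result, Theorem \ref{Main}, is this: {\it Let $W$ be an envelope of size $N$ and put $\ell=C\log^2N$. For every $y\ge1/N$,
\begin{equation}\label{BS1}
\begin{split}
\f1{C\log N}\int_{-2N}^{2N}n_{W/\ell}(x+iy)\,dx&\le\sup_{|V|\le W}\sum_\la(\Im\la-y)_+\\
&\le C\log^2N\int_{\bb R}n_{36W}(x+iy)\,dx,
\end{split}
\end{equation}
and for every $s>1$,
\begin{equation}\label{BS2}
\begin{split}
c_s\int_{1/N}^\infty\int_{-2N}^{2N}&n_{W/\ell}(x+iy)\,y^{s-2}\,dx\,dy\le\sup_{|V|\le W}\sum_\la|\Im\la|^s\\
&\le\sup_{|V|\le W}\sum_\la\dist(\la,\si(H))^s\le C_s\int_0^\infty\!\int_{\bb R}n_{36W}(x+iy)\,y^{s-2}\,dx\,dy.
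\end{split}
\end{equation}
The constants are independent of $H$, $W$, and $N$; in case {\rm(S)} they depend on $d$.}

Thus the non-selfadjoint extremal problem reduces, at every distance $y$ from the axis, to a selfadjoint one. In case (J) the restriction $|x|\le2N$ is vacuous. The lower bounds are attained on average by an explicit random potential. The factor $\ell$ cannot be replaced by $o(\log N)$, but we do not know its optimal size.

In Section \ref{sec4} we draw consequences in case (J). For every $H$, the best exponent $s>1$ in a bound
\begin{equation}\label{LT}
\sum_\la\dist(\la,\si(H))^s\le C(1+\|V\|_p)^r
\end{equation}
is the best exponent in a selfadjoint spectral cluster estimate. So, on the scale of powers, counting singular values never loses anything. We also find exactly when \eqref{Kato} can be improved: {\it \eqref{LT} fails for all $s<p$ if and only if there are arbitrarily large times $T$ and sets of $T^{p+o(1)}$ sites in which $e^{-itH}$ keeps a particle up to time $T$ with probability $T^{-o(1)}$.} The exponent $p$ is therefore optimal for every Jacobi matrix, and for the strongly disordered Anderson model in every dimension. In these cases a generic $V\in\ell^p$ has $\sum|\Im\la|^s=\infty$ for all $s<p$. For the discrete Laplacian on $\bb Z^d$, on the other hand, the exponent can be lowered exactly when $p<d$.

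The main work is in the lower bounds. We take $V=\f12(t_0+t_Q)W$, with one common random phase $t_0$ and independent phases $t_Q$ on small cells $Q$. The common phase makes the resolvent exponentially large in many directions, as we see from the Liv\v sic characteristic function. The independent phases convert large singular values into a large determinant. The idea that random perturbations turn pseudospectrum into spectrum comes from Hager and Sj\"ostrand \cite{HS08}, and the role of complex symmetry for multiplicative perturbations from Sj\"ostrand \cite{Sj09}. Those works concern semiclassical operators. We replace their analysis by an extremal argument modeled on Bunch--Parlett pivoting \cite{BP71}. Plurisubharmonicity in the potential was used for resonances by T.~Christiansen \cite{Ch05}.

\section{Determinant Estimates}\label{sec2}

This section contains the two estimates behind Theorem \ref{Main}: an upper bound for every potential (Theorem \ref{Upper}) and a lower bound for a random one (Theorem \ref{Mean}).

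We write $\cc S_p$ and $\|\cdot\|_p$ for the Schatten classes and norms, $s_j(A)$ for singular values, and $A^{\mathsf T}$ for the transpose. Recall that $\|\Lambda^jA\|=s_1(A)\cdots s_j(A)$. For compact selfadjoint $A$, let $\nn(a;A)$ be the number of eigenvalues exceeding $a>0$. By min-max,
\begin{equation}\label{Weyl}
\nn\Bigl(\sum a_j;\sum A_j\Bigr)\le\sum\nn(a_j;A_j).
\end{equation}
Fix an envelope $W$ of size $N$ and set $R(z)=(H-z)^{-1}$ and $K(z)=W^{1/2}R(z)W^{1/2}$. Besides $n_W$ we use
\[
\nu_W(z)=\nn(1;\Im K(z)),\qquad m_W(z)=\tr\log_+\bigl(W^{1/2}|R(z)|W^{1/2}\bigr)=\int_1^\infty n_{W/\tau}(z)\f{d\tau}\tau.
\]

We have $K(z)\in\cc S_q$, with $q=1$ in case (J) and $q=d$ in case (S). For bounded $B$, the zeros of $\det_q(1+BK(z))$ are the eigenvalues of $H+W^{1/2}BW^{1/2}$ outside $\si(H)$, and orders equal algebraic multiplicities \cite[Lemma 3.2, Proposition 4.1]{Fr18}. If $1+A=(1+A_1)(1+A_2)$ with $A_1\in\cc S_1$ and $A_2\in\cc S_q$, then
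\begin{equation}\label{factor}
{\det}_q(1+A)=\det(1+A_1)\,{\det}_q(1+A_2)\exp\sum_{1\le j<q}\f{(-1)^j}j\tr(A^j-A_2^j).
\end{equation}
This is the definition of $\det_q$ for finite rank operators, and it extends by continuity. See \cite{Si05} for the standard facts on determinants used below.

\begin{theorem}\label{Upper}
Let $F\subset\bb R$ be a closed set containing $\si(H)$, and let $\vr(z)=\dist(z,F)$. Suppose $\phi>0$ is $C^2$ and subharmonic on $\bb C\setminus F$, with $\vr|\nabla\phi|+\vr^2\Delta\phi\le b\,\phi$. If $V=W^{1/2}BW^{1/2}$ with $\|B\|\le1$, then for every $\eps>0$,
\begin{equation}\label{Upper1}
\sum_{\la\notin F}(\phi(\la)-3\eps)_+\le C_b\iint_{\{\phi>\eps\}}m_{12W}\,\phi\,\vr^{-2}\,dx\,dy.
\end{equation}
\end{theorem}

\begin{proof}
We patch together local determinants of finite rank. Whitney's construction \cite[Chapter VI]{St70} provides disks $\bb D_a$ of bounded overlap, with centers $z_a$ and radii $\vr(z_a)/2$, and a smooth partition of unity $\{\psi_a\}$ on $\bb C\setminus F$. Here $\psi_a$ is supported in the concentric disk of half the radius, and $|\nabla^j\psi_a|\le C\vr(z_a)^{-j}$ for $j\le2$. For $z\in\bb D_a$,
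\begin{equation}\label{compare}
\tfrac12|H-z_a|\le|H-z|\le\tfrac32|H-z_a|.
\end{equation}
Let $\kappa_1\ge\kappa_2\ge\cdots$ be the eigenvalues of $W^{1/2}|R(z_a)|W^{1/2}$. Let $P_a$ be the spectral projection for those exceeding $1/4$, and $n_a$ its rank. Put $K_a=(1-P_a)K(1-P_a)$. By \eqref{compare}, on $\bb D_a$ we have
\[
\|K_a\|\le\tfrac12,\qquad\|\Lambda^jK\|\le\prod_{i\le j}2\kappa_i,\qquad\sum_j\log_+(8\kappa_j)\le m_{12W}.
\]
In particular $n_a\log2\le m_{12W}$ there. Since $K-K_a$ has rank at most $2n_a$, the function
\[
f_a=\det\bigl[(1+BK)(1+BK_a)^{-1}\bigr]=\det\bigl[1+B(K-K_a)(1+BK_a)^{-1}\bigr]
\]
is analytic on $\bb D_a$. By \eqref{factor} its zeros are the eigenvalues of $H+V$ in $\bb D_a$, and
\[
\log|f_a|\le\sum_{j\le2n_a}\log(2+2s_j(K))\le Cm_{12W}.
\]
On $\bb D_a\cap\bb D_{a'}$ we have $f_a/f_{a'}=\det[1+B(K_{a'}-K_a)(1+BK_a)^{-1}]$. Exchanging $a$ and $a'$, we see that $\log|f_a/f_{a'}|$ is harmonic and bounded in modulus by $2(n_a+n_{a'})\log3$. Its gradient is thus at most $C(n_a+n_{a'})/\vr$ where the supports of $\psi_a$ and $\psi_{a'}$ meet.

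Put $u=\sum_a\psi_a\log|f_a|$. Locally $u=\log|f_{a'}|+\sum_a\psi_a\log|f_a/f_{a'}|$, and hence
\begin{equation}\label{patch}
u\le Cm_{12W},\qquad\Delta u=2\pi\sum_\la\de_\la+e,\qquad|e|\le Cm_{12W}\,\vr^{-2}.
\end{equation}
Choose a smooth convex $\Phi$ with $\Phi=0$ on $[0,2\eps]$, $\Phi'=1$ on $[3\eps,\infty)$, and $\Phi''\le2/\eps$. Then $(\phi-3\eps)_+\le\Phi(\phi)\le\phi$ and $0\le\Delta\Phi(\phi)\le C_b\phi\vr^{-2}$.

We may assume that the integral in \eqref{Upper1} is finite. If $n_a=0$, then $f_a=1$. If $n_a\ge1$ and $\phi\ge2\eps$ at some point of the support of $\psi_a$, then $\bb D_a$ contributes at least $c_b\eps$ to the integral. So only finitely many terms of $u$ meet the support of $\Phi(\phi)$. We can therefore test \eqref{patch} against $\Phi(\phi)$ without boundary terms, and this gives \eqref{Upper1}.
\end{proof}

For the lower bound, we first divide $X$ into cells on which the large part of any perturbed resolvent is nearly constant. In case (J) this step is trivial.

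\begin{theorem}\label{Cells}
Let $0<\eta<1$. There are a number $M$ with $1/\eta\le M\le C_\eta N^C$ and a family of at most $M$ disjoint cells $Q\subset X$, covering $\{W>0\}$ up to a null set, with the following property. Let $e_Q$ be the normalization of $\chi_QW^{1/2}$, and let $\Pi$ project onto the span of the $e_Q$. If $|z|\le3N$ and $\Im z\ge1/N$, then $K=K(z)$ is a sum $K^\flat+K^\sharp$ of operators equal to their transposes, with
\[
\|K\|\le M,\qquad\|K^\flat\|_1\le M,\qquad\|K^\sharp\|\le\tfrac14.
\]
Moreover, let $\om$ be a function with $|\om|\le1$ such that $1+\om K$ is invertible, and put
\[
G=G_\om=K(1+\om K)^{-1},\qquad G^\sharp=K^\sharp(1+\om K^\sharp)^{-1},\qquad S=G-G^\sharp.
\]
Then for every union $Y$ of $k$ cells,
\begin{equation}\label{cell}
\|\chi_Y(S-\Pi S\Pi)\chi_Y\|_1\le\eta\,\f kM\,(1+\|G\|).
\end{equation}
\end{theorem}

\begin{proof}
In case (J), the cells are the points where $W>0$, and we take $K^\sharp=0$ and $M=N^3/\eta$. Then $S=\Pi S\Pi$.

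In case (S), let $l=d+1$, $E=4^{l+1}N$, $R_0=(-\Delta+E)^{-1}$, and $b=z+E-V_0$. Then $|b|\le2E$, and the resolvent identity gives
\[
R(z)=R^\sharp+(R_0b)^lR(z)(bR_0)^l,\qquad R^\sharp=\sum_{j<2l}(R_0b)^jR_0.
\]
On both $L^2$ and $L^\infty$ we have $\|R^\sharp\|\le4^l/E=1/(4N)$. Put $K^\sharp=W^{1/2}R^\sharp W^{1/2}$ and $\Gamma=W^{1/2}(R_0b)^l$, so that $K^\flat=\Gamma R(z)\Gamma^{\mathsf T}$.

The kernel of $R_0$ is positive and has an integrable gradient, and the kernel of $R_0^d$ lies in $L^2$. So $(R_0b)^l$ maps $L^2$, and $R^\sharp$ maps $L^\infty$, into the bounded Lipschitz functions, with norms at most $CN^C$. The same is then true on $L^2$ for $\cc G=(1+R^\sharp\om W)^{-1}(R_0b)^l$, because $\cc G=(R_0b)^l-R^\sharp\om W\cc G$. Thus $(\cc Gf)(x)=\langle g_x,f\rangle$, where
\[
\|g_x\|\le CN^C,\qquad\|g_x-g_{x'}\|\le CN^C|x-x'|.
\]
In particular $\|\Gamma\|_2$, $\|K^\flat\|_1$, and $\|K\|$ are at most $CN^C$.

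Cut $[-N,N]^d$ into $M=(2N/w)^d$ cubes of side $w$, and let the cells be those on which $W$ is not zero almost everywhere. Put $\Gamma_\om=(1+K^\sharp\om)^{-1}\Gamma=W^{1/2}\cc G$. The projection $\Pi$ replaces $W^{1/2}g$ by $W^{1/2}$ times the $W$-weighted cell averages of $g$. Hence
\[
\|\chi_Y\Gamma_\om\|_2^2\le CN^Ckw^d,\qquad\|\chi_Y(1-\Pi)\Gamma_\om\|_2^2\le CN^Ckw^{d+2}.
\]
Now $S=(1+K^\sharp\om)^{-1}K^\flat(1+\om K)^{-1}$ and
\[
(1+\om K)^{-1}=\bigl[1-(1-\om G)\om K^\flat\bigr](1+\om K^\sharp)^{-1}.
\]
It follows that $S=\Gamma_\om\cc C\,\Gamma_\om^{\mathsf T}$ with $\|\cc C\|\le CN^C(1+\|G\|)$. The left side of \eqref{cell} is therefore at most $CN^Ckw^{d+1}(1+\|G\|)$. Since $w^d=(2N)^d/M$, it suffices to take for $1/w$ an integer of order $C_\eta N^C$.
\end{proof}

Fix $z$ as in Theorem \ref{Cells}. The number $\eta\le10^{-3}$ will be an absolute constant, chosen in the next proof. A \emph{cell function} is constant on each cell and zero elsewhere. Define
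\[
D(\om)=\det\bigl[(1+\om K)(1+\om K^\sharp)^{-1}\bigr]=\det\bigl[1+\om K^\flat(1+\om K^\sharp)^{-1}\bigr].
\]
This function is holomorphic for $\|\om\|_\infty<4$, it satisfies $D(0)=1$, and $|D(\om)|\le e^{2M}$ when $|\om|\le1$.

Suppose $|\om|\le1$ and $D(\om)\ne0$. Let $v$ be a cell function with $|v|\le1$, supported in a union $Y$ of cells. Since $\|G^\sharp\|\le1/3$, the operator $\tilde v=(1+vG^\sharp)^{-1}v=\chi_Y\tilde v\chi_Y$ obeys $\|\tilde v\|\le\f32\|v\|_\infty$ and $\|\tilde v-v\|\le\f12\|v\|_\infty^2$. We have $1+(\om+v)K=(1+vG)(1+\om K)$, the same identity for $K^\sharp$, and $1+vG=(1+vG^\sharp)(1+\tilde vS)$. Consequently,
\begin{equation}\label{ratio}
D(\om+v)=D(\om)\det(1+Z),\qquad Z=\tilde vS\chi_Y.
\end{equation}

The next theorem says that if $G_{\om_0}$ has many large singular values, then a tiny change of $\om_0$ greatly increases $|D|$. This is where the reality of $H$ is essential.

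\begin{theorem}\label{Pivot}
Let $\om_0$ be a cell function with $|\om_0|\le\f12$ and $D(\om_0)\ne0$. Put $\eps=M^{-3}$, and let $\ga(\om_0)$ be the maximum of $\log|D(\om_0+v)/D(\om_0)|$ over cell functions with $|v|\le\eps$. Then for every $n\ge1$,
\[
\sum_{j\le n}\log_+s_j(G_{\om_0})\le C\bigl(n+\ga(\om_0)\bigr)\log M.
\]
\end{theorem}

\begin{proof}
Let $k(v)$ be the number of cells on which $v\ne0$. The function $\log|D(\om_0+v)|-k(v)$ is upper semicontinuous, so it has a maximizer $v_*$ on $\{|v|\le\eps\}$. Put $\om=\om_0+v_*$, $k=k(v_*)$, and $\ga_*=\log|D(\om)/D(\om_0)|$. Comparison with $v=0$ gives
\begin{equation}\label{kgamma}
k\le\ga_*\le\ga(\om_0).
\end{equation}
Below, $G$, $G^\sharp$, and $S$ refer to this $\om$.

We claim that $\|G\|\le200M/\eps=200M^4$. Suppose not. By \eqref{cell} with $Y$ the union of all cells, $\|\Pi S\Pi\|\ge\|G\|/2$. The matrix $S_{QQ'}=\langle e_Q,Se_{Q'}\rangle$ is symmetric, and the largest modulus $a$ of its entries satisfies $a\ge\|G\|/(2M)>100/\eps$. If some diagonal entry has $|S_{QQ}|\ge a/2$, let $Y=Q$. Otherwise let $Y=Q\cup Q'$, where $|S_{QQ'}|=a$. In the second case symmetry gives
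\[
|S_{QQ}S_{Q'Q'}-S_{QQ'}S_{Q'Q}|\ge\tfrac34a^2.
\]
On each cell of $Y$, let $v$ have modulus $100/a$ and direction opposite to $v_*$ (any direction if $v_*=0$ there). Put $v=0$ elsewhere. Then $|v_*+v|\le\eps$. The operator $Z_0=v\Pi S\Pi\chi_Y$ is a matrix of size one or two. In both cases $\|Z_0\|_1\le400$ and $|\det(1+Z_0)|\ge49$. By \eqref{cell}, $\|\chi_Y(S-\Pi S\Pi)\chi_Y\|_1\le5\eta a$. So the operator $Z$ in \eqref{ratio} satisfies
\[
\|Z-Z_0\|_1\le750\eta+200\eps\le10^3\eta.
\]
The determinant is uniformly continuous on bounded subsets of $\cc S_1$. We fix $\eta$ so small that these bounds force $|\det(1+Z)|>e^2$. Since $k(v_*+v)\le k+2$, this contradicts the maximality of $v_*$ and proves the claim.

Now apply \eqref{ratio} with $v=-v_*$ and $Y$ the support of $v_*$. Then $|\det(1+Z)|=e^{-\ga_*}$, and by the claim $\|\tilde vS\|\le402M$. The operator $\tilde v\Pi S\Pi\chi_Y$ has rank at most $k$. By \eqref{cell} it differs from $Z$ by at most $402\eta k\le k$ in trace norm. Therefore
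\[
\prod_i(1+s_i(Z))\le(1+402M)^ke^k.
\]
For every $j$ we have $|\det(1+Z)|\,\|\Lambda^j(1+Z)^{-1}\|\le\prod_i(1+s_i(Z))$. Indeed, for matrices the left side is the product of all but the $j$ smallest singular values of $1+Z$, and the general case follows by approximation. Hence $\|\Lambda^j(1+Z)^{-1}\|\le e^{\ga_*}(CM)^k$.

Finally, put $Z'=\tilde vS(1-\chi_Y)$. Since $Z'Z=(Z')^2=0$, we have $1+\tilde vS=(1+Z')(1+Z)$, and so
\[
G_{\om_0}=G(1+vG)^{-1}=G\,(1+Z)^{-1}(1-Z')(1+vG^\sharp)^{-1}.
\]
This gives $\|\Lambda^jG_{\om_0}\|\le(CM^5)^je^{\ga_*}(CM)^k$. Take the maximum over $0\le j\le n$ and use \eqref{kgamma}.
\end{proof}

We can now introduce the random potential. Let $t_0$ and $t_Q$ be independent and uniformly distributed on the unit circle, and set
\begin{equation}\label{random}
V=\om W,\qquad\om=\tfrac12(t_0+t_Q)\ \text{ on the cell }Q.
\end{equation}
Then $|V|\le W$, and the law of $V$ does not depend on $z$.

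\begin{theorem}\label{Mean}
Let $U(z)=\Ex\log|{\det}_q(1+\om K(z))|$. Then $U\ge0$ on the upper half-plane, and for $|z|\le3N$ and $\Im z\ge1/N$,
\[
U(z)\ge\tfrac14\,\nu_{W/(C\log N)}(z).
\]
\end{theorem}

\begin{proof}
The determinant is holomorphic in $(t_0,(t_Q))$ and equals $1$ at the origin, so $U\ge0$. Fix $z$ in the stated region. By \eqref{factor}, $\det_q(1+\om K)/D(\om)$ is holomorphic and has no zeros for $\|\om\|_\infty<4$. It equals $1$ at $\om=0$. Hence $U(z)=\Ex\log|D(\om)|$.

Let $b=C_0\log M$, with an absolute constant $C_0$ to be chosen, and let $n=\nn(b;\Im K)$. It is enough to show that $U\ge n/4$, and we may assume $n\ge1$. Choose $r\in[\f18,\f14]$ so that no eigenvalue $\mu_j$ of $K$ has modulus $1/r$. By subharmonicity in the $t_Q$ and Jensen's formula,
\[
U\ge\Ex\log|D(t_0/2)|=\sum_j\log_+|\mu_j/2|.
\]
If at least $n/2$ eigenvalues have modulus above $1/r$, this is at least $n/4$. From now on we assume that fewer do, and we put $n'=\lceil n/2\rceil$.

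We first show that
\begin{equation}\label{amplify}
\Ex\sum_{j\le n'}\log_+s_j(G_{rt_0})\ge n'\Bigl(\f b{16}-\log3M\Bigr).
\end{equation}
Let $P$ be the orthogonal projection onto the orthogonal complement of the Riesz subspace of $K$ for $\{|\mu|>1/r\}$. Let $K'$ be the compression of $K$ to the range of $P$. Since the Riesz subspace is invariant, the spectrum of $K'$ lies in $\{|\mu|<1/r\}$, and
\begin{equation}\label{compress}
(1+tK')^{-1}=P(1+tK)^{-1}P=P(1-tG_t)P,\qquad|t|=r.
\end{equation}
The operator $A=\Im K'\ge0$ has at least $n'$ eigenvalues above $b$. The characteristic function
\[
\Theta(t)=1-2itA^{1/2}(1+tK')^{-1}A^{1/2}
\]
is analytic for $|t|\le r$. It is isometric for real $t$, because $\cc R=(1+tK')^{-1}$ then satisfies $\cc R^*-\cc R=2it\cc R^*A\cc R$. Let $g(t)$ be the determinant of the compression of $\Theta(t)$ to the span of the top $n'$ eigenvectors of $A$. Then $|g|\le1$ on $[-r,r]$, and
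\[
\log|g(i\tau)|\ge2n'b\tau+O(\tau^2),\qquad\tau\downarrow0.
\]
The subharmonic function $\log_+|g|$ vanishes on the diameter of the upper half-disk. It is therefore majorized there by the Poisson integral of the odd extension of its values on the semicircle. At $i\tau$ this majorant equals
\[
\f{4\tau}r\int_0^\pi\log_+|g(re^{i\theta})|\sin\theta\,\f{d\theta}{2\pi}+O(\tau^2).
\]
Thus $\Ex\log_+|g(rt_0)|\ge n'br/2\ge n'b/16$. On the other hand, \eqref{compress} and $\|A\|\le M$ give
\[
|g(t)|\le\prod_{j\le n'}3M\max\{1,s_j(G_t)\},\qquad|t|=r.
\]
This proves \eqref{amplify}. If $C_0$ is large, \eqref{amplify} and Theorem \ref{Pivot} imply
\begin{equation}\label{gain}
\Ex\,\ga(rt_0)\ge n'.
\end{equation}

It remains to pass from the maximum $\ga$ to an average. For fixed $t_0$, the function $u(t)=\log|D(rt_0+t/2)|$ of $t=(t_Q)$ is plurisubharmonic and at most $2M$ on the closed unit polydisk. At points with all $|t_Q|\le2\eps$, the Poisson kernel of the polydisk is at least $1/\kappa$, where
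\[
1\le\kappa=\Bigl(\f{1+2\eps}{1-2\eps}\Bigr)^M\le1+5M^{-2}.
\]
Let $\bar u$ be the mean of $u$ over the torus. For $|v|\le\eps$ we get $2M-u(2v)\ge(2M-\bar u)/\kappa$. Maximizing over $v$ yields
\[
\bar u\ge\kappa\bigl(\log|D(rt_0)|+\ga(rt_0)\bigr)-10/M.
\]
Since $r\le\f12$, subharmonicity in $t_0$ gives $U\ge\Ex\,\bar u$ and $\Ex\log|D(rt_0)|\ge0$. By \eqref{gain}, $U\ge n'-10/M\ge n/4$.
\end{proof}

\section{Birman--Schwinger Bounds}\label{sec3}

We begin by translating Theorem \ref{Mean} into a statement on the Riesz means
\[
\cc R_y(V)=\sum_\la(\Im\la-y)_+.
\]

\begin{theorem}\label{Riesz}
Let $W$ be an envelope of size $N$, and let $V$ be the random potential \eqref{random}. Then for all $y_0\ge1/N$,
\[
\Ex\,\cc R_{y_0}(V)\ge\f1{16\pi}\int_{-2N}^{2N}\nu_{W/(C\log N)}(x+iy_0)\,dx.
\]
\end{theorem}

\begin{proof}
Both sides vanish for $y_0\ge N$, so let $y_0<N$. The function $U$ is nonnegative and subharmonic on the upper half-plane, with $\Delta U=2\pi\,\Ex\sum_\la\de_\la$. For $\Im z>N$ we have $\|K(z)\|<1$, and then $U(z)=0$ by the mean value property. Let
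\[
\phi(x+iy)=2N\cos\f x{2N}\,\sinh\f{y-y_0}{2N}\quad\text{for }|x|<\pi N,\ y>y_0,
\]
and let $\phi=0$ elsewhere. Then $\Delta\phi$ is a positive measure on the boundary of this half-strip, with density $\cos(x/2N)$ on the bottom side. Test $\Delta U$ against radial mollifications of $\phi$, and note that such mollification can only increase $U$. In the limit we obtain
\[
2\pi\,\Ex\sum_\la\phi(\la)\ge\cos(1)\int_{-2N}^{2N}U(x+iy_0)\,dx.
\]
Since $\Im\la\le N$, we have $\phi(\la)\le2\sinh(\f12)(\Im\la-y_0)_+$. As $\cos(1)>\sinh(\f12)$, the result follows from Theorem \ref{Mean}.
\end{proof}

We now have everything needed for the main result.

\begin{theorem}\label{Main}
Let $H$ be of type {\rm(J)} or {\rm(S)}, and let $W$ be an envelope of size $N$. Then \eqref{BS1} holds for all $y\ge1/N$ and \eqref{BS2} holds for all $s>1$, with $\ell=C\log^2N$ and constants depending only on $s$ and, in case {\rm(S)}, on $d$. The lower bounds hold for the expectation over \eqref{random} in place of the supremum. The upper bounds hold for all perturbations $W^{1/2}BW^{1/2}$ with $\|B\|\le1$.
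\end{theorem}

\begin{proof}
We start with the lower bounds. Let $z=x+iy$ with $1/N\le y<N$; for larger $y$ the function $n_{W/\ell}$ vanishes. Let $k_0\le C\log N$ be the least integer with $2^{k_0}y\ge2N$. For real $t$,
\[
\f1{|t-z|}\le4\sum_{k=0}^{k_0}\Im\f1{t-x-i2^ky}+\f1{2N}.
\]
Indeed, if $|t-z|\le2N$, it suffices to keep the least $k$ with $|t-z|\le2^ky$. By \eqref{Weyl} and $W\le N$,
\[
n_{W/\ell}(z)\le\sum_{k=0}^{k_0}\nu_{8(k_0+1)W/\ell}(x+i2^ky).
\]
If the constant in $\ell$ is large enough, Theorem \ref{Riesz} gives
\begin{equation}\label{tower}
\int_{-2N}^{2N}n_{W/\ell}(x+iy)\,dx\le16\pi\sum_{0\le k\le C\log N}\Ex\,\cc R_{2^ky}(V).
\end{equation}
As $\cc R_y$ decreases in $y$, this proves the lower bound in \eqref{BS1}. For \eqref{BS2}, integrate \eqref{tower} against $y^{s-2}dy$ and use
\[
s(s-1)\int_0^\infty\cc R_{2^ky}(V)\,y^{s-2}dy=2^{-k(s-1)}\sum_\la(\Im\la)_+^s.
\]

For the upper bounds we use that $n_W(x+iy)$ is even in $y$, decreases in $y>0$, and satisfies
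\begin{equation}\label{scale}
n_{W/\tau}(x+iy)\le n_W(x+i\tau y),\qquad\tau\ge1.
\end{equation}
Theorem \ref{Upper} with $F=\bb R$, $\phi=|\Im z|$, and $3\eps=y$ gives
\[
\cc R_y(V)\le C\int_{y/3}^{12N}\int_{\bb R}m_{12W}(x+iy')\,dx\,\f{dy'}{y'}.
\]
In this range $m_{12W}(x+iy')\le\log(36N^2)\,n_{36W}(x+iy)$. This proves \eqref{BS1}.

For \eqref{BS2}, take $F=\si(H)$. Let $\tilde\vr$ be a regularized distance to $F$ \cite[Chapter VI]{St70}. It is smooth and comparable to $\vr$, with $|\nabla\tilde\vr|+\vr|\nabla^2\tilde\vr|\le C$. Put $h=y^2+\theta\tilde\vr^2$ and $\phi=h^{s/2}$, with $\theta>0$ small. Then $\Delta h\ge2-C\theta$ and $|\nabla h|^2\le(4+C\sqrt\theta)h$. Therefore
\[
\Delta\phi=\f s2h^{s/2-1}\Bigl(\Delta h+\Bigl(\f s2-1\Bigr)\f{|\nabla h|^2}h\Bigr)\ge0
\]
if $\theta$ is small in terms of $s>1$. Moreover $\phi$ is comparable to $\vr^s$ and satisfies the derivative bounds of Theorem \ref{Upper}. Letting $\eps\downarrow0$ there, we get
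\[
\sum_\la\vr(\la)^s\le C_s\iint_{y>0}m_{12W}\,\vr^{s-2}\,dx\,dy.
\]
Substitute $y'=y+\vr(x)$. Then $y'$ is comparable to $\vr(x+iy)$, and $|t-x-iy'|\le2|t-x-iy|$ for $t\in F$. So the integral is at most $C_s\iint m_{24W}(x+iy')(y')^{s-2}dx\,dy'$. Finally, \eqref{scale} shows that
\[
\iint_{y>0}m_{24W}\,y^{s-2}\,dx\,dy\le\int_1^\infty\tau^{-s}d\tau\iint_{y>0}n_{24W}\,y^{s-2}\,dx\,dy.\qedhere
\]
\end{proof}

The last assertion of the theorem covers the complex tridiagonal perturbations of \cite{CZ17}, which are factored in this way there.

To see that a logarithm is needed, let $H$ be the free Jacobi matrix on the half-line and $W=\f12\chi_{\{1\}}$. Since $|\langle\de_1,R(z)\de_1\rangle|\le1$, no potential with $|V|\le W$ creates an eigenvalue. But $\langle\de_1,|R(x+i/N)|\de_1\rangle\ge c\log N$ for $|x|\le1$. So \eqref{BS1} is false if $\ell=o(\log N)$.

\section{Lieb--Thirring Bounds}\label{sec4}

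In this section $H$ is of type (J), and constants may depend on $H$ and on the exponents. For $T>0$, let $P_k$ be the spectral projection of $H$ for $I_k=[k/T,(k+1)/T)$. For finitely supported $W\ge0$ define
\[
\cc M_W(T)=\sum_{k\in\bb Z}\nn(1/T;P_kWP_k)=\sum_{k\in\bb Z}\nn(1/T;W^{1/2}P_kW^{1/2}).
\]
This counts orthogonal states with energy spread $1/T$ in which $W$ has expectation above $1/T$. By \eqref{Weyl} and by taking traces,
\begin{equation}\label{M1}
\cc M_{W_1+W_2}\le\cc M_{2W_1}+\cc M_{2W_2},\qquad\cc M_W(T)\le T\|W\|_1.
\end{equation}
Also $\cc M_W(T)=0$ if $W\le1/T$. Hence
\begin{equation}\label{M2}
\cc M_W(T)\le\cc M_{W'}(T)\le(2T\|W\|_p)^p,\qquad W'=2W\chi_{\{W>1/(2T)\}},\quad p\ge1.
\end{equation}
Let $\al(p)$ be the infimum of all $s\ge0$ for which, with some $C$ and $r$,
\begin{equation}\label{cluster}
\cc M_W(T)\le CT^s(1+\|W\|_p)^r\qquad\text{for all $W$ and all }T\ge1.
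\end{equation}
The function $\al$ is nondecreasing, and $\al(p)\le p$ by \eqref{M2}.

If $0\le s<\al(p)$ and $0<\eps\le1$, then there are arbitrarily large $T$ and functions $W$ with
\begin{equation}\label{extract}
\|W\|_p\le T^\eps,\qquad W>1/T\text{ on its support},\qquad\cc M_W(T)\ge T^s.
\end{equation}
Otherwise, passing to $W'$, we would get \eqref{cluster} for large $T$ and $\|W\|_p\le\f12T^\eps$. In all remaining cases \eqref{M2} bounds $\cc M_W(T)$ by a polynomial in $\|W\|_p$.

\begin{theorem}\label{Exponent}
Let $p>1$ and $s>1$.
\begin{enumerate}[\rm(a)]
\item If $s>\al(p)$, then \eqref{LT} holds for some $C,r$ and all $V\in\ell^p(X)$.
\item If $s<\al(p)$, then \eqref{LT} fails for all $C,r$, even with $\sum|\Im\la|^s$ on the left.
\item If $s<\al(p')$ for some $1\le p'<p$, then $\sum|\Im\la|^s=\infty$ for all $V$ in a dense $G_\de$ subset of $\ell^p(X)$.
\end{enumerate}
\end{theorem}

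\begin{proof}
Isolated eigenvalues of finite multiplicity are stable, so the sums in question are lower semicontinuous on $\ell^p(X)$.

(a) By semicontinuity we may assume that $V$ is finitely supported. Put $y_j=2^jy$. We have $|t-x-iy|^{-1}\le\sum_{j\ge0}2y_j^{-1}\chi_{\{|t-x|\le y_j\}}$. The interval $[x-y_j,x+y_j]$ meets at most three of the intervals $I_k$ of length $y_j$. Each $I_k$ occurs for a set of $x$ of measure at most $3y_j$. Applying \eqref{Weyl} with the thresholds $\f16(j+1)^{-2}$, we find
\[
\int_{\bb R}n_W(x+iy)\,dx\le3\sum_{j\ge0}y_j\,\cc M_{12(j+1)^2W}(1/y_j).
\]
Next, $\int_0^\infty y^{s-1}\cc M_W(1/y)\,dy\le C(1+\|W\|_p)^r$ for some $r$. For $y\le1$ this follows from \eqref{cluster} with an exponent smaller than $s$. For $y>1$ it follows from \eqref{M2}, as the integrand vanishes when $y\ge\|W\|_p$. Thus
\[
\iint_{y>0}n_W\,y^{s-2}\,dx\,dy\le C(1+\|W\|_p)^r\sum_{j\ge0}2^{-j(s-1)}(j+1)^{2r}.
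\]
Now take $W=36|V|$ and use \eqref{BS2}.

(b) For $x\in I_k$ we have $\Im R(x+i/T)\ge\f T2P_k$. Hence $\int\nu_{2W}(x+i/T)\,dx\ge\cc M_W(T)/T$. Suppose that $T$ is large, $W\le T$, and $W$ is supported on at most $T^{2p}$ points. Apply Theorem \ref{Riesz} to the envelope $2CW\log N$ with $N=\lceil T^{2p+1}\rceil$. It yields a potential with
\begin{equation}\label{create}
|V|\le CW\log T,\qquad\cc R_{1/T}(V)\ge\f{\cc M_W(T)}{16\pi T}.
\end{equation}
Note also that
\begin{equation}\label{moment}
\sum_\la|\Im\la|^s\ge T^{1-s}\cc R_{1/T}(V).
\end{equation}
Take $W$ from \eqref{extract} with an exponent $s'\in(s,\al(p))$. Then $\sum|\Im\la|^s\ge cT^{s'-s}$, while $\|V\|_p\le CT^\eps\log T$. For $r\eps<s'-s$ this contradicts \eqref{LT}.

(c) By Baire's theorem it suffices to show that the sum is unbounded near every finitely supported $V_1$. Take $W$ from \eqref{extract} with $p'$ in place of $p$ and an exponent $s'\in(s,\al(p'))$. Write $W=W_1+W_2$, where $W_1=W\chi_{\{W>T^{-\theta}\}}$. Then
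\[
\cc M_{2W_1}(T)\le2T^{1+\theta(p'-1)+\eps p'},\qquad\|W_2\|_p^p\le T^{-\theta(p-p')+\eps p'}.
\]
Choose $\theta$ small and then $\eps$ much smaller. By \eqref{M1}, $\cc M_{2W_2}(T)\ge\f12T^{s'}$. So \eqref{create}, applied to $2W_2$, gives finitely supported potentials $V_T$ such that, along a sequence $T\to\infty$,
\[
\|V_T\|_p\to0,\qquad\cc R_{1/T}(V_T)\ge cT^{s'-1}.
\]

We must show that these eigenvalues survive the addition of a potential near $V_1$. Let $V_1$ be supported on $k$ sites and fix $\rho>0$. Put $V=V_T+V_1+\rho t$, where $t$ has independent uniform phases on these sites and vanishes elsewhere. The function $f_V(z)=\det(1+VR(z))$ is affine in each value of $V$. For an affine function $f$ of one variable and a uniform phase $t_0$,
\[
\Ex\log|f(v+\rho t_0)|=\log\max\{|f(v)|,\rho|f'|\}\ge\log|f(0)|-\log(1+|v|/\rho).
\]
Using this $k$ times gives $\Ex\log|f_V(z)|\ge\log|f_{V_T}(z)|-C$, uniformly in $z$ and $T$.

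Fix $L=10(1+\|H\|+\|V_1\|_\infty+\rho)$. Let $\mu$ be the harmonic measure at $iL$ of the half-plane $\Im z>1/T$. By Jensen's formula,
\[
\cc J(V)=\int\log|f_V|\,d\mu-\log|f_V(iL)|
\]
is the sum over the eigenvalues in this half-plane of its Green function with pole at $iL$. All eigenvalues have $|\la|\le L/2$, so $\cc J(V)$ is comparable to $\cc R_{1/T}(V)$, uniformly in $T$. The same holds for $V_T$. Also $|f_V(iL)|\le2^k|f_{V_T}(iL)|$, because $(V-V_T)(H+V_T-iL)^{-1}$ has rank at most $k$ and norm at most $1$. Hence $\Ex\cc J(V)\ge\cc J(V_T)-C$. Since $s'>1$, some realization has $\cc R_{1/T}(V)\ge cT^{s'-1}$. By \eqref{moment} the sums $\sum|\Im\la|^s$ are unbounded, while $\|V-V_1\|_p\le\rho k^{1/p}+o(1)$.
\end{proof}

A monotone function has at most countably many jumps. So for all but countably many $p$ with $\al(p)>1$, the exponent of convergence of $\{|\Im\la|\}$ equals $\al(p)$ for generic $V\in\ell^p(X)$, and it is never larger.

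We next decide when $\al(p)$ equals Kato's exponent. For a finite set $A\subset X$, let
\[
\cc P(A,T)=\f1{|A|}\sum_{m,n\in A}\f1T\int_0^\infty e^{-t/T}|\langle\de_m,e^{-itH}\de_n\rangle|^2\,dt.
\]
This is the time-averaged probability that a particle started at a random site of $A$ is found in $A$.

\begin{theorem}\label{Dynamics}
Let $p>1$. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item There are no $s<p$, $C$, and $r$ for which \eqref{LT} holds on $\ell^p(X)$.
\item $\al(p)=p$.
\item For every $\eps>0$ there are arbitrarily large $T$ and sets $A$ such that
\[
T^{p-\eps}\le|A|\le T^{p+\eps},\qquad\cc P(A,T)\ge T^{-\eps}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Since $\dist(\la,\si(H))\le\|V\|_p$, the bound \eqref{LT} for one $s$ implies it for all larger $s$, with a larger $r$. So (i) and (ii) are equivalent by Theorem \ref{Exponent}.

Let $P(\cdot)$ be the spectral measure of $H$. The formula $\mu(I\times I')=\tr\bigl(\chi_AP(I)\chi_AP(I')\bigr)$ defines a positive measure on $\bb R^2$, and
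\[
|A|\,\cc P(A,T)=\iint\f{d\mu(a,b)}{1+T^2(a-b)^2}.
\]
Put $q_k=\mu(I_k\times I_k)=\|\chi_AP_k\chi_A\|_2^2$. By Cauchy--Schwarz, $\mu(I_k\times I_l)\le\sqrt{q_kq_l}$. Hence
\begin{equation}\label{Wiener}
\tfrac12\sum_kq_k\le|A|\,\cc P(A,T)\le C\sum_kq_k.
\end{equation}
The eigenvalues of all the operators $\chi_AP_k\chi_A$ lie in $[0,1]$. They add up to $|A|$, and their squares add up to $\sum_kq_k$.

Assume (iii). The eigenvalues not exceeding $T^{-2\eps}$ contribute at most $|A|T^{-2\eps}$ to $\sum_kq_k$. By \eqref{Wiener}, at least $c|A|T^{-\eps}$ eigenvalues exceed $T^{-2\eps}$. So $W=T^{2\eps-1}\chi_A$ satisfies $\cc M_W(T)\ge cT^{p-2\eps}$ and $\|W\|_p\le T^{3\eps}$. Since $\eps$ is arbitrary, \eqref{cluster} forces $s\ge p$.

Assume (ii). Fix a small $\theta>0$ and a much smaller $\eps>0$. Take $W$ from \eqref{extract} with $s=p-\eps$, and let $A$ be its support. Then $|A|\le T^{p+p\eps}$. By \eqref{M1}, the function $W_1=W\chi_{\{W>T^{\theta-1}\}}$ satisfies
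\[
\cc M_{2W_1}(T)\le2T^{p-\theta(p-1)+p\eps}\le\tfrac12T^{p-\eps}.
\]
As $W-W_1\le T^{\theta-1}\chi_A$, at least $\f12T^{p-\eps}$ of the above eigenvalues exceed $\f12T^{-\theta}$. For large $T$ this gives $|A|\ge T^{p-3\theta}$ and, by \eqref{Wiener}, $\cc P(A,T)\ge T^{-3\theta}$.
\end{proof}

We close with operators on $\bb Z^d$. Let $A_L=[-L,L]^d\cap\bb Z^d$. We say that $H$ has \emph{transport exponent at most $\beta$} if for all $L,T\ge1$,
\[
\f1{|A_L|}\sum_{n\in A_L}\f1T\int_0^\infty e^{-t/T}\sum_m|m-n|^2|\langle\de_m,e^{-itH}\de_n\rangle|^2\,dt\le CT^{2\beta}.
\]
Every $H$ of finite range has transport exponent at most $1$, because its commutators with the coordinates are bounded. Consider the Anderson model with a bounded, compactly supported single-site density. At large disorder,
\[
\Ex\sup_t\sum_m|m|^2|\langle\de_m,e^{-itH}\de_0\rangle|^2<\infty
\]
by \cite{Ai94}. The ergodic theorem then shows that $\beta=0$ is admissible almost surely.

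\begin{theorem}\label{Examples}
Let $X=\bb Z^d$ and $p>1$.
\begin{enumerate}[\rm(a)]
\item If $H$ has transport exponent at most $\beta$ and $p\ge d\beta$, then $\al(p)=p$. If $p>d\beta$, then a generic $V\in\ell^p$ has $\sum|\Im\la|^s=\infty$ for all $s<p$.
\item If $H$ is the discrete Laplacian, then \eqref{LT} holds for some $s<p$ if and only if $p<d$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Let $L=T^{(p+\eps/2)/d}$, so that $L/T^\beta\to\infty$. By Chebyshev's inequality, a particle started at a random site of $A_L$ is found in $A_{2L}$ with probability tending to $1$. Thus $\cc P(A_{2L},T)\ge c$, and Theorem \ref{Dynamics} gives $\al(p)=p$. For the second statement, apply this with $p'<p$ close to $p$, and use Theorem \ref{Exponent}(c) for a sequence $s\uparrow p$.

(b) In view of (a), it remains to treat $p<d$. In terms of Bessel functions, $|\langle\de_m,e^{-itH}\de_n\rangle|=\prod_j|J_{m_j-n_j}(2t)|$. The addition formula $\sum_lJ_l(2t)^2e^{il\xi}=J_0(4t\sin\f\xi2)$, Parseval's identity, and $|J_0(x)|\le C(1+|x|)^{-1/2}$ give $\sum_lJ_l(2t)^4\le Ct^{-1}\log(2+t)$. By Cauchy--Schwarz,
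\[
\sum_{m\in A}|\langle\de_m,e^{-itH}\de_n\rangle|^2\le C|A|^{1/2}\bigl(t^{-1}\log(2+t)\bigr)^{d/2}.
\]
Use this for $t\ge T^{1-\theta}$, and the trivial bound $1$ for smaller $t$. If $\theta$ is small in terms of $d-p$, we obtain $\cc P(A,T)\le CT^{-\theta}$ whenever $|A|\le T^{p+\theta}$. So condition (iii) of Theorem \ref{Dynamics} fails.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ai94} M.~Aizenman, \emph{Localization at weak disorder: some elementary bounds}, Rev. Math. Phys. \textbf{6} (1994), 1163--1182.

\bibitem{Bo17} S.~B\"ogli, \emph{Schr\"odinger operator with non-zero accumulation points of complex eigenvalues}, Comm. Math. Phys. \textbf{352} (2017), 629--639.

\bibitem{BC23} S.~B\"ogli and J.-C.~Cuenin, \emph{Counterexample to the Laptev--Safronov conjecture}, Comm. Math. Phys. \textbf{398} (2023), 1349--1370.

\bibitem{BP25} S.~B\"ogli and S.~Petpradittha, \emph{Optimal Lieb--Thirring type inequalities for Schr\"odinger and Jacobi operators with complex potentials}, arXiv:2510.02288.

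\bibitem{BS21} S.~B\"ogli and F.~\v Stampach, \emph{On Lieb--Thirring inequalities for one-dimensional non-self-adjoint Jacobi and Schr\"odinger operators}, J. Spectr. Theory \textbf{11} (2021), 1391--1413.

\bibitem{BGK09} A.~Borichev, L.~Golinskii, and S.~Kupin, \emph{A Blaschke-type condition and its application to complex Jacobi matrices}, Bull. Lond. Math. Soc. \textbf{41} (2009), 117--123.

\bibitem{BP71} J.~R.~Bunch and B.~N.~Parlett, \emph{Direct methods for solving symmetric indefinite systems of linear equations}, SIAM J. Numer. Anal. \textbf{8} (1971), 639--655.

\bibitem{CZ17} J.~S.~Christiansen and M.~Zinchenko, \emph{Lieb--Thirring inequalities for complex finite gap Jacobi matrices}, Lett. Math. Phys. \textbf{107} (2017), 1769--1780.

\bibitem{Ch05} T.~Christiansen, \emph{Several complex variables and the distribution of resonances in potential scattering}, Comm. Math. Phys. \textbf{259} (2005), 711--728.

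\bibitem{CF24} J.-C.~Cuenin and R.~L.~Frank, \emph{Open problem: Violation of locality for Schr\"odinger operators with complex potentials}, arXiv:2409.11285.

\bibitem{DHK09} M.~Demuth, M.~Hansmann, and G.~Katriel, \emph{On the discrete spectrum of non-selfadjoint operators}, J. Funct. Anal. \textbf{257} (2009), 2742--2759.

\bibitem{Fr18} R.~L.~Frank, \emph{Eigenvalue bounds for Schr\"odinger operators with complex potentials. III}, Trans. Amer. Math. Soc. \textbf{370} (2018), 219--240; arXiv:1510.03411.

\bibitem{FS17} R.~L.~Frank and J.~Sabin, \emph{Restriction theorems for orthonormal functions, Strichartz inequalities, and uniform Sobolev estimates}, Amer. J. Math. \textbf{139} (2017), 1649--1691.

\bibitem{HS08} M.~Hager and J.~Sj\"ostrand, \emph{Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators}, Math. Ann. \textbf{342} (2008), 177--243.

\bibitem{Ha13} M.~Hansmann, \emph{Variation of discrete spectra for non-selfadjoint perturbations of selfadjoint operators}, Integral Equations Operator Theory \textbf{76} (2013), 163--178.

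\bibitem{HK11} M.~Hansmann and G.~Katriel, \emph{Inequalities for the eigenvalues of non-selfadjoint Jacobi operators}, Complex Anal. Oper. Theory \textbf{5} (2011), 197--218.

\bibitem{Ka87} T.~Kato, \emph{Variation of discrete spectra}, Comm. Math. Phys. \textbf{111} (1987), 501--504.

\bibitem{Si05} B.~Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., Providence, RI, 2005.

\bibitem{Sj09} J.~Sj\"ostrand, \emph{Eigenvalue distribution for non-self-adjoint operators with small multiplicative random perturbations}, Ann. Fac. Sci. Toulouse Math. \textbf{18} (2009), 739--795.

\bibitem{St70} E.~M.~Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton Univ. Press, Princeton, NJ, 1970.

\end{thebibliography}

\end{document}
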